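\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sch}{\operatorname{Sch}}

\begin{document}

\title[The horospherical Minkowski problem]{The Minkowski problem for horospherically convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the horospherical Minkowski problem in $\Hy^{n+1}$, $n\ge2$, with no symmetry or regularity assumption. A nonzero finite measure on the sphere at infinity is the surface area measure of a horospherically convex body if and only if every point carries less than half of its mass, or it consists of two equal atoms. The body is unique, up to translations along an axis in the second case. We also solve the horospherical $p$-Minkowski problem for $0<p<n$.

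The main step is a sharp Brunn--Minkowski inequality in hyperbolic space: the radius of the ball of equal volume is a concave function of the horospherical support function. We determine all cases of equality.

As an application, we obtain uniqueness for a family of Monge--Amp\`ere equations for the Schouten tensor of conformal metrics on $\s^n$.
\end{abstract}

\maketitle

\section{Introduction}

Minkowski's problem asks which measures on the sphere arise by pushing forward the area of the boundary of a Euclidean convex body under the Gauss map, and whether the measure determines the body. It was solved by Minkowski, Alexandrov, Fenchel and Jessen, and the uniqueness rests on the Brunn--Minkowski inequality (see \cite{Sch}). In 2022, Li and Xu \cite{LX} posed the corresponding problem in hyperbolic space, with horoballs in place of half-spaces.

To state it, let $b_z$ be the Busemann function of $z\in\s^n=\partial_\infty\Hy^{n+1}$ that vanishes at a fixed origin. For $u\in C(\s^n)$ set
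\[
[u]=\{X\in\Hy^{n+1}:\ b_z(X)\le u(z)\text{ for all }z\in\s^n\}.
\]
A set $K=[u]$ with nonempty interior is called a horospherically convex body, or simply a \emph{body}. Its \emph{horospherical support function} is $u_K(z)=\max_Kb_z$. Almost every $X\in\partial K$ lies on exactly one supporting horosphere, and the center $G(X)\in\s^n$ of this horosphere defines the hyperbolic Gauss map. The \emph{surface area measure} and the \emph{$p$-surface area measure} of $K$ are
\[
S_K=G_*(\mathcal H^n|_{\partial K}),\qquad S_{p,K}=e^{-pu_K}S_K .
\]
The \emph{horospherical $p$-Minkowski problem} is to characterize the measures $\mu$ of the form $S_{p,K}$, and to decide whether $\mu$ determines $K$. The case $p=0$ is the horospherical Minkowski problem. For even measures, the following is known.

\begin{theorem}[Li--Xu \cite{LX}, Li--Wan--Xu \cite{LWX}]
Let $p\in\R$, and let $\mu$ be a nonzero even measure on $\s^n$ which either has a smooth positive density or is finitely supported. Then $S_{p,K}=\lambda\mu$ for some origin-symmetric body $K$ and some $\lambda>0$.
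\end{theorem}

For $p=0$ and smooth even data, Chen \cite{Chen} obtained solutions without the factor $\lambda$. Uniqueness has been studied for constant densities (see \cite{LX,LW}). As far as we know, both existence and uniqueness have remained open for general measures. The obstacle to uniqueness is the lack of a Brunn--Minkowski inequality. Li and Xu conjectured one and proved special cases of it. Assouline and Klartag \cite{AK} proved a different one, for horocyclic sums in the hyperbolic plane.

Throughout the paper $n\ge2$. A \emph{lens} is a body which is the intersection of two horoballs, and its \emph{axis} is the geodesic joining their centers. Our main result is the following.

\begin{quote}
{\bf Theorem A.} {\it Let $\mu$ be a nonzero finite Borel measure on $\s^n$, with total mass $|\mu|$.
\begin{itemize}
\item[(a)] There is a body $K$ with $S_K=\mu$ if and only if either $\mu(\{z\})<|\mu|/2$ for all $z\in\s^n$, or $\mu$ consists of two atoms of equal mass. In the first case $K$ is unique. In the second case $K$ is a lens, unique up to translations along its axis.
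\item[(b)] Let $0<p<n$. There is a body $K$ with $S_{p,K}=\mu$ if and only if $\mu$ is not concentrated at one point. This body is unique.
\end{itemize}}
\end{quote}

\begin{remark}
In particular, fix $k\ge3$ distinct points at infinity. Positive numbers $a_1,\dots,a_k$ are the facet areas of a polytope bounded by horospheres centered at these points exactly when each $a_i$ is smaller than the sum of the others. Thus the polygon inequalities replace Minkowski's condition $\sum a_i\nu_i=0$. Part (b) fails for $p\ge n$ (Remark \ref{rem:p}), but a version with prescribed volume holds for all $p\ge0$ (Theorem \ref{thm:vol}).
\end{remark}

Let $V(K)$ be the volume of $K$, and let $r(K)$ be the radius of a geodesic ball of volume $V(K)$. Theorem A is derived from the following inequality.

\begin{quote}
{\bf Theorem B.} {\it Let $K,L\subset\Hy^{n+1}$ be bodies, let $0<s<1$, and set $K_s=[(1-s)u_K+su_L]$. Then
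\[
r(K_s)\ge(1-s)\,r(K)+s\,r(L).
\]
Equality holds if and only if $K=L$, or $K$ and $L$ are concentric balls, or $K$ is a lens and $L$ is a translate of $K$ along its axis.}
\end{quote}

\begin{remark}
The body $K_s$ does not depend on the origin. For $1/2\le p\le2$, the $p$-sum of Li and Xu is the body $\Omega$ with $e^{pu_\Omega}=(1-s)e^{pu_K}+se^{pu_L}$. For the volume, their conjecture reads $e^{pr(\Omega)}\ge(1-s)e^{pr(K)}+se^{pr(L)}$. Since $\Omega\supset K_s$, Theorem B proves it when $V(K)=V(L)$. For unequal volumes it gives the geometric mean on the right-hand side, and we do not prove the conjecture in that case. Theorem B itself is the endpoint $p=0$, which is formally analogous to the logarithmic Brunn--Minkowski inequality of \cite{BLYZ}. Translated lenses show that it fails for means of any order $p<0$.
\end{remark}

Our approach shares its setting with the work of Barbosa, Cavalcante and Espinar \cite{BCE} on the Min-Oo conjecture, which builds on \cite{EGM}. They regard a conformal factor on $\s^n$ as a horospherical support function, so that dilating the metric moves a hypersurface through its parallel family, and they obtain rigidity by comparison with geodesic spheres. We use the same parallel family and the same models, but we compare second variations of the volume. The amount by which the second variation of a polytope exceeds that of the ball of equal volume can only grow when the polytope is slid inwards. This leads to a contradiction as the polytope collapses to a point.

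Some further ideas are borrowed from Euclidean convexity. The spectral form of the Brunn--Minkowski inequality is due to Hilbert, and its logarithmic version to Kolesnikov and Milman \cite{KM}. The passage from polytopes to general bodies is in the spirit of Putterman \cite{Put}. Applying the Brunn--Minkowski inequality to the facets goes back to Alexandrov (see also \cite{SvH}), and our existence proof follows his variational method. The condition on atoms is the one under which the conformal barycenter of Douady and Earle \cite{DE} exists.

\section{Preliminaries}

\subsection{Representation formula and surface area measure}

In the hyperboloid model, with $X=(X_0,x)$ and origin $(1,0)$, we have $b_z(X)=\log(X_0-\langle x,z\rangle)$. This function has unit gradient and is convex. It is strictly convex along every geodesic that does not end at $z$. Its maximum on the ball $B(X,t)$ is $b_z(X)+t$.

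Every body is compact and convex, and satisfies $K=[u_K]$. For $t\ge0$, the set $[u_K-t]$ consists of the centers of the balls of radius $t$ contained in $K$. If $M$ is the midpoint of two points $X,Y$ at distance $d$, then $X+Y=2\cosh(d/2)M$. Hence
\begin{equation}\label{eq:ball}
X,Y\in[u]\quad\Longrightarrow\quad B\big(M,\log\cosh(d/2)\big)\subset[u],
\end{equation}
and the same holds for any intersection of horoballs. In particular, such a set has at most one point if its interior is empty.

Let $g_0$ be the round metric. The Schouten tensor of $g=e^{-2u}g_0$ is
\[
\Sch_g=\nabla^2u+du\otimes du+\tfrac12(1-|\nabla u|^2)g_0,
\]
and we take this as a definition if $n=2$. The next result is used only in Section \ref{sec:conf}.

\begin{theorem}[{\cite{EGM}, \cite[Section 5]{ACW}}]\label{thm:rep}
Let $u\in C^\infty(\s^n)$ and $g=e^{-2u}g_0$. Then $\Sch_g>g/2$ if and only if $u=u_K$ for a smooth body $K$ with principal curvatures $\kappa_i>1$. In this case the eigenvalues of $g^{-1}\Sch_g$ are $\frac12+\frac1{\kappa_i-1}$, and
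\[
dS_K=e^{nu}\det{}_{g_0}\big(\Sch_g-\tfrac12g\big)\,dz .
\]
\end{theorem}

For general bodies we need the following analogue of Alexandrov's variational lemma (cf. \cite{LWX}).

\begin{lemma}\label{lem:basic}
Let $K=[u]$ be a body.
\begin{itemize}
\item[(a)] We have $u=u_K$ on $\supp S_K$, and $K=\bigcap_{z\in\supp S_K}\{b_z\le u(z)\}$.
\item[(b)] Let $u_m\to u$ uniformly, and let $E_m$ be closed sets converging to $\s^n$ in the Hausdorff distance. Then $K_m=\bigcap_{z\in E_m}\{b_z\le u_m(z)\}$ converges to $K$, and $S_{K_m}\to S_K$ weakly.
\item[(c)] If $u_s=u+sf+o(s)$ in $C(\s^n)$, then $\frac d{ds}\big|_{s=0}V([u_s])=\int f\,dS_K$.
\end{itemize}
\end{lemma}

\begin{proof}
Use polar coordinates $(\rho,\vartheta)$ about an interior point of $K$. Along each ray, the convex function $b_z$ reaches the value $u(z)$ at a single distance $R\in(0,\infty]$. This distance is continuous in $(\vartheta,z,u(z))$. Where it is finite it is smooth, and there $\partial_\rho b_z\ge c/R$.

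The radial function of $K$ is $\rho(\vartheta)=\min_zR$. Every minimizer is the center of a supporting horosphere, so for almost every $\vartheta$ there is a unique minimizer $z(\vartheta)$, and it is the value of $G$. Thus
\[
\int f\,dS_K=\int_{\s^n}f(z(\vartheta))\,\frac{\sinh^n\rho(\vartheta)}{\partial_\rho b_{z(\vartheta)}}\,d\vartheta .
\]
Since $z(\vartheta)\in\supp S_K$ almost everywhere, the two convex sets in (a) have the same radial function almost everywhere. This gives (a). In (b), the radial functions converge uniformly and the minimizers converge almost everywhere. In (c), the radial function is Lipschitz in $s$ at $s=0$, with derivative $f(z(\vartheta))/\partial_\rho b_{z(\vartheta)}$ almost everywhere. Dominated convergence completes both proofs.
\end{proof}

It follows that a Hausdorff limit of bodies with nonempty interior is a body, and that $S_K$ depends continuously on $K$. Also, $\supp S_K$ has at least two points, and it has exactly two only for lenses.

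\subsection{Geodesic balls}

Let $A(K)=|S_K|$ be the area of $\partial K$. We regard the radius $r$ of a ball and the quantities
\[
A_0=|\s^n|\sinh^nr,\qquad \Phi=\tfrac1nA_0\tanh r
\]
as functions of its volume $V$. Differentiating in $V$,
\begin{equation}\label{eq:Phi}
r'=\frac1{A_0},\qquad r''=-\frac1{A_0\Phi},\qquad \Phi'=\frac{n+1}n-n\frac{\Phi^2}{A_0^2}.
\end{equation}
In particular $\Phi\le\frac{n+1}nV$. The isoperimetric inequality in $\Hy^{n+1}$ states that $A(K)\ge A_0(V(K))$, with equality only for balls (see \cite{BZ}).

\section{The case of polytopes}

We first prove Theorem B, in infinitesimal form, for finite intersections of horoballs. The general case will follow by approximation.

\subsection{Second variation of the volume}

Fix distinct points $z_1,\dots,z_k\in\s^n$, $k\ge2$, and write $b_i=b_{z_i}$. For $u\in\R^k$ let $P(u)=\bigcap_i\{b_i\le u_i\}$. We call $P(u)$ a \emph{polytope} if it has nonempty interior, and the set $U$ of such $u$ is open and convex. Let $a_i$ be the area of the facet $F_i=P(u)\cap\{b_i=u_i\}$, so that $S_P=\sum a_i\delta_{z_i}$ and $A=\sum a_i$. For $i\ne j$ put
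\[
\theta_{ij}=\tfrac14|z_i-z_j|^2e^{-u_i-u_j}.
\]

To describe $F_i$, use the half-space model $\{(x,\xi):x\in\R^n,\ \xi>0\}$ with origin $(0,1)$ and $z_i=\infty$. The other $z_j$ become points $c_j\in\R^n$. With $y=e^{-u_i}$, the horoballs are $\{\xi\ge y\}$ and $\{|x-c_j|^2+\xi^2\le y\xi/\theta_{ij}\}$. Hence $\theta_{ij}<1$ on $U$, and $F_i=D_i\times\{y\}$, where
\begin{equation}\label{eq:facet}
D_i=\bigcap_{j\ne i}\overline B(c_j,R_j),\qquad R_j^2=y^2\big(\theta_{ij}^{-1}-1\big),\qquad a_i=y^{-n}|D_i|.
\end{equation}
Let $\Sigma_j=D_i\cap\partial B(c_j,R_j)$.

The $a_i$ are continuous, and $\partial_iV=a_i$ by the coarea formula. By Lemma \ref{lem:app}, $V\in C^2(U)$. We denote by $Q=(V_{ij})$ its Hessian, viewed both as a matrix and as a quadratic form. Differentiating \eqref{eq:facet} in the direction $f\in\R^k$ gives
\begin{equation}\label{eq:Q}
(Qf)_i=na_if_i+\sum_{j\ne i}V_{ij}\,(f_j-f_i+2\theta_{ij}f_i),\qquad V_{ij}=\frac{y^{2-n}|\Sigma_j|}{2\theta_{ij}R_j}\ge0 .
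\end{equation}
We set $h_i=2\sum_{j\ne i}\theta_{ij}V_{ij}$ and
\begin{gather*}
\|f\|^2=\sum_ia_if_i^2,\qquad H(f)=\sum_ih_if_i^2,\qquad \cD(f)=\sum_{i<j}V_{ij}(f_i-f_j)^2,\\
\cE(f)=\sum_{i<j}(1-\theta_{ij})V_{ij}(f_i-f_j)^2,\qquad \cS(f)=\sum_{i<j}\theta_{ij}V_{ij}(f_i+f_j)^2 .
\end{gather*}
Then
\begin{equation}\label{eq:forms}
Q(f)=n\|f\|^2+H(f)-\cD(f)=n\|f\|^2+\cS(f)-\cE(f).
\end{equation}

Call $i$ \emph{active} if $a_i>0$. If $i$ is inactive, then $a_i$ attains its minimum at $u$, so the $i$-th row of $Q$ vanishes. Deleting the inactive horoballs does not change $P$, by Lemma \ref{lem:basic}(a). Nor does it change the remaining entries of $Q$, because it can only increase the functions $a_j$ and does not change their values at $u$. Therefore
\[
\beta(P)=\max_{\|f\|=1}\Big(Q(f)-\frac{(a\cdot f)^2}{\Phi}\Big),\qquad \Phi=\Phi(V(P)),
\]
depends only on $P$. By \eqref{eq:Phi}, the function $u\mapsto r(P(u))$ satisfies
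\begin{equation}\label{eq:D2r}
D^2r(f,f)\le\beta(P)\,\|f\|^2/A_0 .
\end{equation}
Our goal is to show that $\beta\le0$. We start with two rough bounds.

\begin{lemma}\label{lem:rough}
Suppose that $P$ contains a ball of radius $\eta$ and has diameter at most $1/\eta$. Then there are $C,\delta>0$, depending only on $n$ and $\eta$, such that
\[
Q(f)\le C\|f\|^2-\delta H(f)\qquad\text{and}\qquad Q(f)\le CH(f)-\delta\|f\|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that all indices are active. Let $X$ be the center of the ball. Set $\omega=\cosh d(X,\cdot)$ and $w_i=e^{b_i(X)-u_i}\in[e^{-1/\eta},e^{-\eta}]$.

In the coordinates used for $F_i$, write $X=(x_1,\xi_1)$. Then $w_i=y/\xi_1$ and $w_j=\theta_{ij}(|x_1-c_j|^2+\xi_1^2)/(y\xi_1)$, while $\omega(x,y)=(|x-x_1|^2+y^2+\xi_1^2)/(2y\xi_1)$. For $x\in\Sigma_j$, with outer unit normal $\nu=(x-c_j)/R_j$, expanding $|x_1-c_j|^2$ about $x$ gives
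\[
w_j-w_i+2\theta_{ij}w_i=2\theta_{ij}\,\omega(x,y)+\frac{2\theta_{ij}R_j}{y\xi_1}\langle\nu,x_1-x\rangle .
\]
Average this over $\Sigma_j$, insert it in \eqref{eq:Q}, and use $\int_{\partial D_i}\langle\nu,x_1-x\rangle=-n|D_i|$. We obtain $(Qw)_i=2\sum_j\theta_{ij}V_{ij}\,\overline\omega_j$, where $\overline\omega_j$ is the mean of $\omega$ on $\Sigma_j\times\{y\}$. Thus
\[
h_i\cosh\eta\le(Qw)_i\le h_i\cosh(1/\eta).
\]

Since $V_{ij}\ge0$ for $i\ne j$, every positive vector $g$ satisfies $Q(f)\le\sum(Qg)_if_i^2/g_i$. Also $(Q\mathbf1)_i=na_i+h_i$, where $\mathbf 1=(1,\dots,1)$. The choices $g=\mathbf1-w$ and $g=w-\frac12e^{-1/\eta}\mathbf1$ give the two inequalities.
\end{proof}

\subsection{Sliding through parallel polytopes}

For $t\le0$ let $P_t=P(u+t\mathbf1)=[u_P+t]$. This is a polytope for $t$ in an interval $(t_*,0]$, and $P_{t_*}$ is a point. Along this family
\begin{equation}\label{eq:dta}
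\frac{da_i}{dt}=na_i+h_i .
\end{equation}
In particular, an index which is active at some time stays active afterwards.

For each polytope $P$ choose a maximizer $f$ in the definition of $\beta=\beta(P)$. Let $\bar f=(a\cdot f)/A$ and $g=f-\bar f\mathbf1$, so that $a\cdot g=0$ and $A\bar f^2+\|g\|^2=1$. Define
\begin{equation}\label{eq:Gamma}
\Gamma(P)=A\bar f^2\Big[n\Big(\frac{A^2}{A_0^2}-1\Big)+\frac{n+2}n\,\frac{\beta A}{\Phi}\Big]+\frac{\beta^2}n+\cS(g)-Q(g)+\beta\,\cD(g).
\end{equation}
The following lemma is the central computation of the paper.

\begin{lemma}\label{lem:dini}
For every polytope $P$,
\[
\liminf_{\epsilon\downarrow0}\frac{\beta(P_{-\epsilon})-\beta(P)}\epsilon\ge\Gamma(P).
\]
\end{lemma}

\begin{proof}
We may assume that all indices are active at $u$, and hence near $u$. Consider a line with direction $f$ passing near $u$, and denote derivatives along it by primes. Put $\sigma_i=a_i'/a_i=(Qf)_i/a_i$. Fix $i$, and abbreviate $\theta=\theta_{ij}$ and $d=f_j-f_i$. From \eqref{eq:facet},
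\[
R_j''=\frac{y^2}{2\theta R_j}\Big(d^2-4\theta f_i^2-\frac{(d+2\theta f_i)^2}{2(1-\theta)}\Big).
\]
By Lemma \ref{lem:app}, $\ell=|D_i|^{1/n}$ is a concave $C^1$ function of the radii. So $\ell''\le\sum_j(\partial\ell/\partial R_j)R_j''$ in the sense of distributions. Since $a_i=(e^{u_i}\ell)^n$, it follows that
\[
a_i''\le a_i\Big(\frac{n-1}n\sigma_i^2+2f_i\sigma_i-nf_i^2\Big)+\sum_{j\ne i}V_{ij}\Big(d^2-4\theta f_i^2-\frac{(d+2\theta f_i)^2}{2(1-\theta)}\Big).
\]

Now sum over $i$. We have $\sum a_if_i\sigma_i=Q(f)$. By \eqref{eq:forms}, $2Q(f)+2\cD(f)-2H(f)=2n\|f\|^2$. Also $d+2\theta f_i=(1-\theta)d+\theta(f_i+f_j)$, so the squares coming from the pairs $(i,j)$ and $(j,i)$ add up to at least $2(1-\theta)^2d^2$. Hence
\begin{equation}\label{eq:Xi}
A''\le\Xi:=\frac{n-1}n\sum_ia_i\sigma_i^2+n\|f\|^2-\cE(f),
\end{equation}
and $\Xi$ is continuous near $u$. As $\frac d{dt}V(u+t\mathbf1)=A(u+t\mathbf 1)$, taking second difference quotients in the direction $f$ yields
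\[
Q_u(f)-Q_{u-\epsilon\mathbf1}(f)\le\int_{-\epsilon}^0\Xi(u+t\mathbf1)\,dt .
\]

Keep $f$ and $\beta$ fixed, and let $B(t)$ be the value of $Q(f)-(a\cdot f)^2/\Phi-\beta\|f\|^2$ at $u+t\mathbf1$. Then $B(0)=0$. At $u$, the Euler--Lagrange equation of $f$ is $\sigma_i=m+\beta f_i$, where $m=A\bar f/\Phi$. By the symmetry of $Q$, \eqref{eq:forms} and \eqref{eq:dta},
\[
\frac d{dt}(a\cdot f)=\sum a_i\sigma_i,\qquad \frac d{dt}\|f\|^2=\sum a_i\sigma_if_i+\cD(f).
\]
Therefore $\limsup_{\epsilon\downarrow0}(B(0)-B(-\epsilon))/\epsilon$ is at most
\begin{align*}
&\Xi-2m\sum a_i\sigma_i+m^2A\Phi'-\beta\sum a_i\sigma_if_i-\beta\cD(f)\\
&\quad=-\frac1n\sum a_i\sigma_i^2-m\sum a_i\sigma_i+m^2A\Phi'+n\|f\|^2-\cE(f)-\beta\cD(f)\\
&\quad=Am^2\Big(\Phi'-\frac{n+1}n\Big)-\frac{n+2}n\beta Am\bar f-\frac{\beta^2}n+nA\bar f^2+n\|g\|^2-\cE(g)-\beta\cD(g).
\end{align*}
By \eqref{eq:Phi} and \eqref{eq:forms}, the last line equals $-\Gamma(P)$. Thus $B(-\epsilon)\ge\epsilon\,\Gamma(P)-o(\epsilon)$. Testing the definition of $\beta(P_{-\epsilon})$ with $f$ proves the lemma.
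\end{proof}

To integrate this inequality we must pass the times at which facets disappear.

\begin{lemma}\label{lem:int}
Let $t_*<t_1<t_2\le0$, $\gamma\ge0$ and $\beta_1<\beta(P_{t_2})$. Suppose that $\Gamma(P_t)\ge\gamma$ whenever $t\in(t_1,t_2]$ and $\beta(P_t)>\beta_1$. Then
\[
\beta(P_{t_1})\ge\beta(P_{t_2})+\gamma(t_2-t_1).
\]
\end{lemma}

\begin{proof}
We first show that $\limsup_{t\downarrow t_0}\beta(P_t)\le\beta(P_{t_0})$ for every $t_0\in(t_*,0)$.

Let $O$ be the set of indices active at $t_0$. Let $I$ be the set of the other indices which are active for all $t>t_0$. The remaining indices are inactive for $t$ near $t_0$ and can be ignored. For $i\in I$ we have $a_i\to0$ and $h_i\to0$ as $t\downarrow t_0$, by continuity, and $V_{ij}\le Ch_i$ for $j\neq i$. Moreover $h_i/a_i\to\infty$, because \eqref{eq:Q} and the Euclidean isoperimetric inequality give
\[
h_i\ge c\,|\partial D_i|\ge c'a_i^{(n-1)/n}.
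\]

Fix $\beta'>\beta(P_{t_0})$, and let $B'$ be the form $Q(f)-(a\cdot f)^2/\Phi-\beta'\|f\|^2$ at time $t$. Split $f=f_O+f_I$. For $t$ near $t_0$ we have $B'(f_O)\le-c|f_O|^2$ by continuity, and $B'(f_I)\le-cH(f_I)$ by the first inequality of Lemma \ref{lem:rough}. Here $|\cdot|$ is the Euclidean norm. The mixed term is bounded by
\[
C|f_O|\sum_{i\in I}h_i|f_i|=o(1)\,|f_O|\,H(f_I)^{1/2}.
\]
Hence $B'\le0$, that is, $\beta(P_t)\le\beta'$.

Now, for small $\epsilon>0$, consider the set of $t\in[t_1,t_2]$ such that $\beta(P_t)\ge\beta(P_{t_2})+(\gamma-\epsilon)(t_2-t)$. On this set $\beta(P_t)>\beta_1$. It contains its infimum by the semicontinuity just proved, and the infimum is $t_1$ by Lemma \ref{lem:dini}. Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\subsection{Comparison with geodesic balls}

\begin{theorem}\label{thm:poly}
Every polytope satisfies $\beta(P)\le0$. Consequently, $u\mapsto r(P(u))$ is concave on $U$.
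\end{theorem}

\begin{proof}
Suppose that $\beta_0=\beta(P)>0$.

\begin{quote}
{\bf Claim A:} {\it $\beta(P_t)\ge\beta_0$ for all $t\in(t_*,0]$.}
\end{quote}

\begin{proof}[Proof of Claim A]
Consider any polytope with $\beta>0$. Since $a\cdot g=0$, we have $Q(g)\le\beta\|g\|^2$. Using also $A\ge A_0$ and $\|g\|\le1$ in \eqref{eq:Gamma}, we get
\begin{equation}\label{eq:Gpos}
\Gamma\ge\beta\Big(\frac A\Phi\,A\bar f^2+\cD(g)-\Big(1-\frac\beta n\Big)\|g\|^2\Big).
\end{equation}
By \eqref{eq:forms}, $\cD(g)\ge\max(n-\beta,0)\|g\|^2$. Hence $\Gamma\ge0$, and Lemma \ref{lem:int} applies with $\beta_1=\gamma=0$.
\end{proof}

Next we study the collapse. Put $\tau=t-t_*$. For small $\tau>0$ the set of active indices is constant, and we delete the others. The constants in the rest of this proof may depend on $P$, but not on $\tau$.

\begin{quote}
{\bf Claim B:} {\it For small $\tau>0$ we have $c/\tau\le h_i/a_i\le C/\tau$, $c\tau A\le V\le\tau A$, and $\beta(P_t)\le C$.}
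\end{quote}

\begin{proof}[Proof of Claim B]
Move the origin to the point $P_{t_*}$. Every facet converges to this point, so $P_t=\bigcap\{b_i\le\tau\}$. Since $\bigcap\{b_i\le0\}$ is a single point, for each $x$ there is an index $i$ with $\langle x,z_i\rangle\le0$. Therefore
\begin{equation}\label{eq:X0}
1\le X_0\le e^\tau\quad\text{on }P_t .
\end{equation}

By \eqref{eq:facet}, $D_i$ is the set $D(\varrho)=\{x\in\R^n:|x|^2+q(x)\le\varrho\}$, where $\varrho=1-e^{-2\tau}$ and $q(x)=\max_j(-2\langle x,c_j\rangle)$. The function $q$ is positively homogeneous. It is nonnegative because $D(0)$ is a point. Hence $\sqrt\kappa\,D(\varrho)\subset D(\kappa\varrho)\subset\kappa D(\varrho)$ for $\kappa\ge1$, and so
\[
\frac n2\le\frac{d\log|D(\varrho)|}{d\log\varrho}\le n .
\]
As $h_i/a_i=\frac d{dt}\log|D_i|$, the first assertion follows. By \eqref{eq:dta} it implies $0\le dA/dt\le CA/\tau$, and integration gives the second. It also gives $V_{ij}\le Ca_i/\tau$ for $j\ne i$.

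For the last assertion, let $W(u)=\int_{P(u)}X_0\,d\mathrm{vol}$. This is the Lebesgue measure of
\[
\big\{x\in\R^{n+1}:\ \sqrt{1+|x|^2}-\langle x,z_i\rangle\le e^{u_i}\text{ for all }i\big\}.
\]
By the Euclidean Brunn--Minkowski inequality, $W^{1/(n+1)}$ is concave in the variables $e^{u_i}$. Its partial derivatives in $u$ are $W_i=\int_{F_i}X_0$, so $W$ is $C^2$ by Lemma \ref{lem:app}. The concavity reads
\[
D^2W(f,f)\le\frac n{n+1}\,\frac{(\sum W_if_i)^2}W+\sum W_if_i^2 .
\]
The derivative of $W_i$ in the direction $f$ is given by \eqref{eq:Q} with three changes. The factor $a_i$ is replaced by $W_i$. Each $V_{ij}$ is multiplied by the mean of $X_0$ on $F_i\cap F_j$. Finally, $f_i$ times the integral over $F_i$ of the normal derivative of $X_0$ is added. Hence, by \eqref{eq:X0} and $V_{ij}\le Ca_i/\tau$,
\[
|D^2W(f,f)-Q(f)|\le C\|f\|^2 .
\]
Furthermore $W\ge V$, $|a\cdot f|\le\sqrt A\,\|f\|$ and $|\sum W_if_i-a\cdot f|\le C\tau\sqrt A\,\|f\|$. Since $\tau A\le CV$ and $\Phi\le\frac{n+1}nV$, we conclude that $Q(f)\le(a\cdot f)^2/\Phi+C\|f\|^2$.
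\end{proof}

By Claim B, for small $\tau$ we have $A/\Phi\ge c/\tau$ and $\cD(g)\ge H(g)-Q(g)\ge(c/\tau-C)\|g\|^2$. So \eqref{eq:Gpos} and Claim A give $\Gamma(P_t)\ge c\beta_0/\tau$. By Lemma \ref{lem:int}, $\beta(P_t)$ increases by a fixed positive amount each time $\tau$ is halved. This contradicts $\beta(P_t)\le C$. The concavity follows from \eqref{eq:D2r}.
\end{proof}

The case of equality requires a version of this theorem that survives approximation.

\begin{theorem}\label{thm:strict}
Let $K$ be a body which is neither a ball nor a lens. Then there is $\epsilon>0$ such that $\beta(P)\le-\epsilon$ for every polytope $P$, with any number of facets, within Hausdorff distance $\epsilon$ of $K$.
\end{theorem}

\begin{proof}
All indices are taken to be active, and constants depend only on $K$. Lemma \ref{lem:rough} holds uniformly near $K$.

\begin{quote}
{\bf Claim:} {\it There is $\delta_0>0$ such that $\cS(g)-Q(g)\ge\delta_0\|g\|^2$ whenever $P$ is close to $K$ and $a\cdot g=0$.}
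\end{quote}

\begin{proof}[Proof of Claim]
Suppose not. By Theorem \ref{thm:poly}, $Q(g)\le0$ when $a\cdot g=0$. So there is a sequence of polytopes $P\to K$, and of vectors $g$, with
\[
a\cdot g=0,\qquad\|g\|=1,\qquad\cS(g)\to0,\qquad Q(g)\to0 .
\]
Lemma \ref{lem:rough} and \eqref{eq:forms} give $c\le H(g)\le C$ and $\cE(g)\le\cD(g)\le C$. We will show that $K$ is a lens.

First, by \eqref{eq:facet} and \eqref{eq:Q}, the $(n-1)$-dimensional measure of $F_i\cap F_j$ is $2\sqrt{\theta_{ij}(1-\theta_{ij})}\,V_{ij}$. Thus the function on $\partial P$ equal to $g_i^2$ on $F_i$ has total variation at most
\[
2\sum_{i<j}\sqrt{\theta_{ij}(1-\theta_{ij})}\,V_{ij}\,|g_i^2-g_j^2|\le2\sqrt{\cE(g)\,\cS(g)}\longrightarrow0 .
\]
The boundaries $\partial P$ are uniformly bi-Lipschitz to $\s^n$ by radial projection. By the Poincar\'e inequality for $BV$ functions, $g^2-1/A(P)$ tends to $0$ in $L^1(\partial P)$. Hence, weakly,
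\begin{equation}\label{eq:abs}
\sum_i|g_i|\,a_i\,\delta_{z_i}\longrightarrow A(K)^{-1/2}S_K .
\end{equation}

Next, consider the measures
\[
\pi=\sum_ig_i^+a_i\,\delta_{z_i},\qquad \nu=\sum_{i\ne j}V_{ij}\,g_i^+g_j^-\,\delta_{z_i}.
\]
We have $|\nu|\le\cD(g)$ and $H(g)\le2\cS(g)+4|\nu|$. So, along a subsequence, $\pi\to\pi_\infty$ and $\nu\to\nu_\infty\ne0$. Given $\chi\in C^1(\s^n)$, write $\chi_i=\chi(z_i)$. Expanding the quadratic form gives
\begin{equation}\label{eq:chi}
Q(\chi g^+)=Q(g,\chi^2g^+)+\int\chi^2\,d\nu-\sum_{i<j}V_{ij}\,g_i^+g_j^+(\chi_i-\chi_j)^2 .
\end{equation}
Since $(\chi_i-\chi_j)^2\le C_\chi\theta_{ij}$, the last sum is at most $C_\chi\cS(g)$, which tends to $0$.

The form $B(f)=(a\cdot f)^2/\Phi-Q(f)$ is nonnegative by Theorem \ref{thm:poly}, and $B(g)\to0$. Moreover,
\[
B(\chi^2g^+)\le C_\chi+\cD(\chi^2g^+)\le C_\chi\big(1+\cD(g)+H(g)\big)
\]
is bounded. By the Cauchy--Schwarz inequality, $Q(g,\chi^2g^+)=-B(g,\chi^2g^+)\to0$. Now \eqref{eq:chi} and $B(\chi g^+)\ge0$ yield
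\[
\int\chi^2\,d\nu_\infty\le C\Big(\int\chi\,d\pi_\infty\Big)^2
\]
for all $\chi\in C^1(\s^n)$, and hence for all continuous $\chi$.

Pick $z\in\supp\nu_\infty$. Every $\chi$ annihilated by $\pi_\infty$ vanishes at $z$, so $\pi_\infty$ is a multiple of $\delta_z$. The same argument applies to $-g$. By \eqref{eq:abs}, $S_K$ is supported on at most two points. Thus $K$ is a lens, a contradiction.
\end{proof}

Since $K$ is not a ball, $A/A_0\ge1+c$ near $K$. If $-1\le\beta\le0$, the maximizer $f$ satisfies $Q(f)\ge-1$. Then Lemma \ref{lem:rough} bounds $H(f)$, and hence $\cD(g)=\cD(f)$. Therefore \eqref{eq:Gamma} and the Claim give
\[
\Gamma\ge2\gamma-C|\beta|
\]
for some $\gamma>0$ and all polytopes in a neighborhood of $K$ with $\beta\ge-1$.

By Lemma \ref{lem:basic}(b) there is $T>0$ such that, if $P$ is close enough to $K$, then $P_t$ lies in this neighborhood for all $t\in[-T,0]$. Choose $\epsilon$ small, with $2\epsilon\le\min(1,\gamma/C,\gamma T)$. If $\beta(P)>-\epsilon$, Lemma \ref{lem:int} with $\beta_1=-2\epsilon$ gives $\beta(P_{-T})>-\epsilon+\gamma T>0$. This contradicts Theorem \ref{thm:poly}.
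\end{proof}

\section{Proof of Theorem B}

Put $f=u_L-u_K$, $u_s=u_K+sf$ and $K_s=[u_s]$ for $0\le s\le1$. These sets are bodies because the $b_z$ are convex. Fix a dense sequence of distinct points $z_i\in\s^n$, and let
\[
P^k(s)=\bigcap_{i\le k}\{b_{z_i}\le u_s(z_i)\}.
\]

\subsection{The inequality}
By Theorem \ref{thm:poly}, each function $r_k(s)=r(P^k(s))$ is concave. As $k\to\infty$, it decreases to $r(K_s)$. Hence $s\mapsto r(K_s)$ is concave, which proves the inequality.

\subsection{The case of equality}
Equality clearly holds for concentric balls. It holds for translated lenses because $K_s$ is then contained in a third translate.

Conversely, if equality holds for one $s$, then $r(K_s)$ is affine on $[0,1]$. There are three cases.

\emph{Case 1: some $K_{s_0}$, $0<s_0<1$, is neither a ball nor a lens.} By Lemma \ref{lem:basic}(b), Theorem \ref{thm:strict} and \eqref{eq:D2r}, there is an interval $I\ni s_0$ such that
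\[
r_k''(s)\le-c\int f^2\,dS_{P^k(s)}
\]
for all $s\in I$ and all large $k$. Integrate this against a nonnegative test function and let $k\to\infty$. Since the limit of $r_k$ is affine, $\int f^2\,dS_{K_s}=0$ on $I$. Thus $u_K=u_L=u_{s_0}$ on $\supp S_{K_{s_0}}$. By Lemma \ref{lem:basic}(a), both $K$ and $L$ lie in $K_{s_0}$. Equality of the radii then forces $K=K_{s_0}=L$.

\emph{Case 2: some $K_{s_0}$, $0<s_0<1$, is a lens.} Let $\{z,z'\}=\supp S_{K_{s_0}}$, and let $\Lambda_s=\{b_z\le u_s(z)\}\cap\{b_{z'}\le u_s(z')\}$. Then $K\subset\Lambda_0$, $L\subset\Lambda_1$ and $K_{s_0}=\Lambda_{s_0}$. Since $r(\Lambda_s)$ is concave, we get $K=\Lambda_0$ and $L=\Lambda_1$, and $r(\Lambda_s)$ is affine.

By \eqref{eq:facet}, a lens that cuts a segment of length $2\tau$ from its axis has
\begin{equation}\label{eq:lens}
a_1=a_2=|B^n|\,(e^{2\tau}-1)^{n/2}.
\end{equation}
So its volume radius is a real analytic function of $\tau>0$, comparable to $\tau^{(n+2)/(2n+2)}$ as $\tau\to0$. Such a function is not affine on any interval. As $\tau$ is affine in $s$ along the family $\Lambda_s$, it must be constant. Hence $L$ is a translate of $K$ along its axis.

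\emph{Case 3: every $K_s$, $0<s<1$, is a ball.} Let $X_s$ be its center. By Lemma \ref{lem:basic}(a), $u_s(z)=r(K_s)+b_z(X_s)$ for all $z$, so $b_z(X_s)$ is affine in $s$. Let $M$ be the midpoint of $X_s$ and $X_{s'}$. By convexity, $b_z(M)\le b_z(X_{(s+s')/2})$ for all $z$, which forces $M=X_{(s+s')/2}$. Then the strict convexity of $b_z$ gives $X_s=X_{s'}$. Hence $K$ and $L$ are concentric balls. This completes the proof of Theorem B. \qed

\medskip

We record two consequences.

\begin{corollary}\label{cor:mink}
For all bodies $K$ and $L$,
\[
\int(u_L-u_K)\,dS_K\ge A_0(V(K))\,\big(r(L)-r(K)\big),
\]
and equality implies that $K$ and $L$ are as in the equality case of Theorem B.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:basic}(c), the derivative of $r(K_s)$ at $s=0$ is $A_0^{-1}\int f\,dS_K$. By concavity it is at least $r(L)-r(K)$, with equality only if $r(K_s)$ is affine.
\end{proof}

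Write $E_p(t)=(e^{pt}-1)/p$ for $p>0$, and $E_0(t)=t$. For $t\ne0$, $E_p(t)$ is strictly increasing in $p$.

\begin{lemma}\label{lem:par}
For every body $K$ and every $t\in\R$,
\[
V([u_K+t])\ge V(K)+A(K)\,E_n(t).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dta}, $e^{-nt}A(P(u+t\mathbf1))$ is nondecreasing in $t\in\R$. So $V(P(u+t\mathbf1))$ is a convex function of $e^{nt}$. By approximation, the same is true of $V([u_K+t])$. Its derivative at $t=0$ is $A(K)$, by Lemma \ref{lem:basic}(c).
\end{proof}

\section{Proof of Theorem A}

We call $\mu$ \emph{$0$-admissible} if $\mu(\{z\})<|\mu|/2$ for all $z$. For $p>0$, we call it \emph{$p$-admissible} if its support has at least two points. Set
\[
J(u)=\int E_p(u)\,d\mu .
\]
If $S_{p,K}=\lambda\mu$ and $L$ is any body, Corollary \ref{cor:mink} gives
\begin{equation}\label{eq:J}
\begin{split}
\lambda\big(J(u_L)-J(u_K)\big)&=\int E_p(u_L-u_K)\,dS_K\\
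&\ge\int(u_L-u_K)\,dS_K\ge A_0(V(K))\big(r(L)-r(K)\big).
\end{split}
\end{equation}

\subsection{Solutions with prescribed volume}

\begin{theorem}\label{thm:vol}
Let $p\ge0$ and let $\mu$ be $p$-admissible. For every $v>0$ there is exactly one body $K(v)$ of volume $v$ such that $S_{p,K(v)}=\lambda(v)\mu$ for some $\lambda(v)>0$. Both $K(v)$ and $\lambda(v)$ depend continuously on $v$.
\end{theorem}

\begin{proof}
Let $K$ and $L$ be two solutions of volume $v$. Applying \eqref{eq:J} in both orders, we find equality throughout. So either $K=L$, or they are translated lenses. If $p=0$, lenses are excluded by \eqref{eq:lens} and admissibility. If $p>0$, equality also gives $u_K=u_L$ on $\supp S_K$, so the translation is trivial. This proves uniqueness.

For existence, let $j(X)=\int E_p(b_z(X))\,d\mu(z)$. We claim that $j(X)\to\infty$ as $X\to\infty$. At $X=(\cosh\rho,\vartheta\sinh\rho)$ we have
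\[
e^{b_z(X)}\ge\max\big(e^{-\rho},\ (1-\langle\vartheta,z\rangle)\sinh\rho\big).
\]
If $p>0$, the claim follows because $\int(1-\langle\vartheta,z\rangle)^p\,d\mu(z)$ has a positive minimum in $\vartheta$. If $p=0$, by compactness there is $\epsilon>0$ such that every cap $\{1-\langle\vartheta,z\rangle<\epsilon\}$ has mass at most $(\frac12-\epsilon)|\mu|$. Then $j(X)\ge2\epsilon|\mu|\rho-C$ for large $\rho$.

Since $J(u_K)\ge j(X)$ for every $X\in K$, the Blaschke selection theorem provides a body $K$ minimizing $J(u_K)$ among bodies of volume $v$. Let $f\in C(\s^n)$ satisfy $\int f\,dS_K=0$. By Lemma \ref{lem:basic}(c) there is $t(s)=o(s)$ such that $[u_K+sf+t(s)]$ has volume $v$. Because $u_{[u]}\le u$, we have $J(u_K+sf+t(s))\ge J(u_K)$ for small $s$ of either sign. Hence $\int fe^{pu_K}\,d\mu=0$. It follows that $S_K=\lambda e^{pu_K}\mu$ for some $\lambda>0$.

Finally, comparison with the centered ball of volume $v$ gives
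\begin{equation}\label{eq:Jball}
J(u_{K(v)})\le|\mu|\,E_p\big(r(K(v))\big).
\end{equation}
So $K(v)$ stays in a bounded set when $v$ is bounded. By Lemma \ref{lem:basic}(b), any subsequential limit of $K(v)$ as $v\to v_0>0$ is a solution of volume $v_0$. Continuity now follows from uniqueness.
\end{proof}

\subsection{Existence and uniqueness for admissible measures}
Let $0\le p<n$ and let $\mu$ be $p$-admissible. We have
\[
\lambda(v)\int e^{pu_{K(v)}}\,d\mu=A(K(v)).
\]
As $v\to0$, the bodies $K(v)$ stay in a bounded set, and their diameters tend to $0$ by \eqref{eq:ball}. Hence $A(K(v))\to0$ and $\lambda(v)\to0$. As $v\to\infty$, the isoperimetric inequality and \eqref{eq:Jball} give
\[
\lambda(v)\,|\mu|\ge|\s^n|\,e^{-pr}\sinh^nr\longrightarrow\infty,\qquad r=r(K(v)).
\]
So $\lambda(v)=1$ for some $v$, which proves existence.

Now suppose that $S_{p,K}=S_{p,L}=\mu$. Choose $t\in\R$ with $J(u_K+t)=J(u_L)$. Then also $J(u_L-t)=J(u_K)$. Applying \eqref{eq:J} with $L$ as the solution, we get $V([u_K+t])\le V(L)$. This is trivially true if $[u_K+t]$ has empty interior. By Lemma \ref{lem:par},
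\[
V(L)-V(K)\ge A(K)E_n(t)\ge A(K)E_p(t)=J(u_L)-J(u_K),
\]
and the second inequality is strict unless $t=0$. Exchanging $K$ and $L$ gives the opposite inequality. Hence $t=0$ and $V(K)=V(L)$. By Theorem \ref{thm:vol}, $K=L$.

\subsection{The remaining measures}
Since $\supp S_K$ has at least two points, part (b) is proved. If $\mu$ consists of two equal atoms, every solution of $S_K=\mu$ is a lens whose axis joins them. By \eqref{eq:lens}, exactly one value of $\tau$ gives the right mass.

It remains to show that, if $\mu=S_K$ has an atom of mass at least $|\mu|/2$, then $\mu$ consists of two equal atoms. Place the atom at $\infty$ in the half-space model. Up to an additive function of $c$ that does not depend on the body, the support function at $c\in\R^n$ is
\[
\tilde u(c)=\max_{(x,\xi)\in K}\log\frac{|x-c|^2+\xi^2}\xi .
\]
The function $e^{\tilde u}$ is strictly convex and proper. After a horizontal translation, we may assume that its minimum is at $c=0$.

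Let $L$ be the image of $K$ under the isometry $(x,\xi)\mapsto(2x,2\xi)$. Then $u_L-u_K$ equals $-\log2$ at $\infty$, and it equals $\log2+\tilde u(c/2)-\tilde u(c)$ at $c\in\R^n$. Since $r(L)=r(K)$, Corollary \ref{cor:mink} gives
\[
0\le\big(|\mu|-2\mu(\{\infty\})\big)\log2+\int_{\R^n}\big(\tilde u(c/2)-\tilde u(c)\big)\,d\mu(c).
\]
The first term is nonpositive, and the integrand is negative for $c\ne0$. Hence $\mu(\{\infty\})=\mu(\{0\})=|\mu|/2$. This completes the proof of Theorem A. \qed

\begin{remark}\label{rem:p}
Let $\mu$ be a multiple of the round measure $dz$. By Theorem \ref{thm:vol}, for every $p\ge0$ the only possible solutions are centered balls, for which $dS_p=e^{-pr}\sinh^nr\,dz$. If $p\ge n$, there is no solution for large multiples. If $p>n$, there are two solutions for small multiples. So the bound $p<n$ in Theorem A is sharp.
\end{remark}

\section{Uniqueness for conformal metrics}\label{sec:conf}

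Through Theorem \ref{thm:rep}, our results become statements about fully nonlinear equations on the sphere.

\begin{theorem}
Let $0\le p<n$ and let $F$ be a positive smooth function on $\s^n$. There is at most one smooth metric $g=e^{-2u}g_0$ such that
\[
e^{(n-p)u}\det{}_{g_0}\big(\Sch_g-\tfrac12g\big)=F,\qquad\Sch_g>\tfrac12g .
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:rep}, a solution $u$ is the support function of a body $K$ with $dS_{p,K}=F\,dz$. This measure has no atoms, so Theorem A determines $K$, and hence $u$.
\end{proof}

Theorem A also provides a generalized solution for every such $F$. We do not study its regularity here.

\section{Appendix A: intersections of Euclidean balls}

We include the elementary facts about facets that were used in Section 3.

\begin{lemma}\label{lem:app}
Let $c_1,\dots,c_m$ be distinct points of $\R^n$, $n\ge2$, and let $D(R)=\bigcap_j\overline B(c_j,R_j)$ for $R\in(0,\infty)^m$. For every continuous function $\omega$, the integral $\int_{D(R)}\omega$ is $C^1$ in $R$, with
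\[
\frac\partial{\partial R_j}\int_{D(R)}\omega=\int_{D(R)\cap\partial B(c_j,R_j)}\omega\,d\mathcal H^{n-1}.
\]
If $\omega$ depends smoothly on further parameters, the integral is jointly $C^1$. Moreover, $|D(R)|^{1/n}$ is concave on the convex set where it is positive.
\end{lemma}

\begin{proof}
In polar coordinates about $c_j$, the integral over $D(R)$ is the integral, from $0$ to $R_j$, of the right-hand side viewed as a function of the $j$-th radius. Since $n\ge2$, two spheres with distinct centers meet in an $\mathcal H^{n-1}$-null set. So the right-hand side is continuous in $R$ and in the parameters, by dominated convergence. This proves the first two assertions.

Finally, $D((1-s)R+sR')\supset(1-s)D(R)+sD(R')$. The concavity therefore follows from the Euclidean Brunn--Minkowski inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} B. Andrews, X. Chen and Y. Wei, \emph{Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. \textbf{23} (2021).

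\bibitem{AK} R. Assouline and B. Klartag, \emph{Horocyclic Brunn--Minkowski inequality}, Adv. Math. \textbf{436} (2024).

\bibitem{BCE} E. Barbosa, M. P. Cavalcante and J. M. Espinar, \emph{Min-Oo conjecture for fully nonlinear conformally invariant equations}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{BLYZ} K. J. B\"or\"oczky, E. Lutwak, D. Yang and G. Zhang, \emph{The log-Brunn--Minkowski inequality}, Adv. Math. \textbf{231} (2012).

\bibitem{BZ} Yu. D. Burago and V. A. Zalgaller, \emph{Geometric inequalities}, Springer, 1988.

\bibitem{Chen} L. Chen, \emph{Non-normalized solutions to the horospherical Minkowski problem}, preprint.

\bibitem{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986).

\bibitem{EGM} J. M. Espinar, J. A. G\'alvez and P. Mira, \emph{Hypersurfaces in $\Hy^{n+1}$ and conformally invariant equations: the generalized Christoffel and Nirenberg problems}, J. Eur. Math. Soc. \textbf{11} (2009).

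\bibitem{KM} A. V. Kolesnikov and E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. \textbf{277} (2022).

\bibitem{LW} H. Li and Y. Wan, \emph{Classification of solutions to the isotropic horospherical $p$-Minkowski problem in hyperbolic plane}, preprint.

\bibitem{LWX} H. Li, Y. Wan and B. Xu, \emph{The discrete horospherical $p$-Minkowski problem in hyperbolic space}, Adv. Math. \textbf{453} (2024).

\bibitem{LX} H. Li and B. Xu, \emph{Hyperbolic $p$-sum and horospherical $p$-Brunn--Minkowski theory in hyperbolic space}, arXiv:2211.06875.

\bibitem{Put} E. Putterman, \emph{Equivalence of the local and global versions of the $L^p$-Brunn--Minkowski inequality}, J. Funct. Anal. \textbf{280} (2021).

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{SvH} Y. Shenfeld and R. van Handel, \emph{Mixed volumes and the Bochner method}, Proc. Amer. Math. Soc. \textbf{147} (2019).

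\end{thebibliography}

\end{document}
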